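\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\title{The smallest faithful representations of the braid groups: The Lawrence--Krammer--Bigelow representation is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the least dimension of a faithful linear representation of the braid group $B_n$ for every $n\geq 70$: it is exactly $n(n-1)/2$. The lower bound holds over every field. Moreover, every faithful representation of this dimension is a specialization of the Lawrence--Krammer--Bigelow representation, twisted by a character. The proof uses a new way of passing from the kernel of the Burau representation of $B_5$ to the kernels of larger representations. The same construction shows that the irreducible Jones representation of $B_n$ associated with a Young diagram is unfaithful whenever the first row has more than $3n/4$ boxes.
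\end{abstract}

\tableofcontents

\section{Introduction}

The reduced \textit{Burau representation} of the braid group $B_n$ has dimension $n-1$, and for over fifty years it was the main candidate for a faithful representation. It is faithful for $n\leq 3$. By work of Moody~\cite{moody}, Long and Paton~\cite{longpaton}, and Bigelow~\cite{big5}, it is unfaithful for $n\geq 5$. For $n=4$, Datta~\cite{datta} obtained strong restrictions on its kernel, and a proof of faithfulness has since been announced by Bharathram, Birman and Brendle~\cite{bbb}.

Datta points to two matters beyond the case $n=4$ itself. The first is dimension: faithfulness makes $3$ the least size of a matrix realization of $B_4$ (see also~\cite{button}). The second is the behavior, for larger $n$, of the other irreducible summands of the Jones representation~\cite{jones}.

For general $n$, Bigelow~\cite{biglinear} and Krammer~\cite{krammer} proved that a representation of Lawrence~\cite{lawrence} is faithful. Its dimension is $\binom n2$. This leaves a wide gap above the Burau representation, and raises the basic question of \textit{how small a faithful representation of $B_n$ can be}.

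The lower bounds that we can extract from the literature are linear in $n$. Formanek~\cite{formanek} and Sysoeva~\cite{sysoevan,sysoevan1} classified the irreducible complex representations of dimension at most $n+1$ for $n\geq 10$, and all of them are unfaithful. Larsen and Rowell~\cite{lr} restricted the possible dimensions of unitary representations in a linear range. For mapping class groups, Brevidelli~\cite{brev} recently obtained a lower bound quadratic in the genus.

In this paper, we answer the question exactly for all $n\geq 70$. A classification of small representations is not enough for this purpose. Several families of irreducible representations have dimension only slightly less than $\binom n2$, including one of dimension $\binom n2-1$, and we must construct elements in their kernels. One of these families is the Jones representation for the diagram $(n-2,2)$, so the two matters above are closely linked. Our proofs do not depend on the case $n=4$.

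\subsection{The main result}

We write $\sigma_1,\dots,\sigma_{n-1}$ for the Artin generators of $B_n$, and we follow the conventions of~\cite[Section 3]{krammer}.

\begin{definition}\label{defL}
Let $K$ be a field and let $q,t\in K^\times$. The \textit{Lawrence--Krammer--Bigelow representation} $L_n(q,t)$ has basis $x_{ij}$, $1\leq i<j\leq n$, and action
\[
\begin{array}{ll}
\sigma_kx_{k,k+1}=tq^2x_{k,k+1},&\\
\sigma_kx_{ik}=(1-q)x_{ik}+qx_{i,k+1},& i<k,\\
\sigma_kx_{i,k+1}=x_{ik}+tq^{k-i+1}(q-1)x_{k,k+1},& i<k,\\
\sigma_kx_{kj}=tq(q-1)x_{k,k+1}+qx_{k+1,j},& k+1<j,\\
\sigma_kx_{k+1,j}=x_{kj}+(1-q)x_{k+1,j},& k+1<j,\\
\sigma_kx_{ij}=x_{ij},& j<k\text{ or }k+1<i,\\
\sigma_kx_{ij}=x_{ij}+tq^{k-i}(q-1)^2x_{k,k+1},& i<k<k+1<j.
\end{array}
\]
A \textit{twist} of a representation is its tensor product with a character $B_n\to K^\times$.
\end{definition}

\begin{theorem}\label{main}
Let $n\geq 70$ and let $K$ be any field. Every faithful representation of $B_n$ over $K$ has dimension at least $\binom n2$. If its dimension is $\binom n2$, then over the algebraic closure of $K$ it is irreducible and isomorphic to a twist of some $L_n(q,t)$.
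\end{theorem}

By the theorem of Bigelow and Krammer, $L_n(q,t)$ is faithful when $q,t\in\mathbb R$ are algebraically independent. We obtain the following consequence.

\begin{corollary}
For $n\geq 70$, the group $B_n$ embeds in $\mathrm{GL}_d(\mathbb R)$, or in $\mathrm{GL}_d(\mathbb C)$, if and only if $d\geq n(n-1)/2$.
\end{corollary}

Our second result concerns the \textit{Hecke algebra} $H_n(q)$, the quotient of $K[B_n]$ by the relations $(\sigma_i-1)(\sigma_i+q)=0$. For $K=\mathbb Q(q)$, its irreducible modules are the \textit{irreducible Jones representations}. They are indexed by Young diagrams with $n$ boxes, and $(n)$ gives the trivial representation.

\begin{theorem}\label{hecke}
For every $r\geq 1$ there is a non-central braid $c_r\in B_{4r+1}$ with the following property. For every $n\geq 4r+1$, every field $K$ and every $q\in K^\times$, the braid $c_r$ acts trivially on each $H_n(q)$-module generated by a vector fixed by $B_{n-r}$.

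In particular, an irreducible Jones representation of $B_n$ is unfaithful if the first row of its diagram has more than $3n/4$ boxes.
\end{theorem}

For example, the Temperley--Lieb representation $(n-2,2)$ is unfaithful for all $n\geq 9$. To our knowledge, unfaithfulness for generic $q$ was previously known only for hook diagrams, which come from the Burau representation, and for rectangular diagrams, which factor projectively through the mapping class group of the sphere~\cite{jones}.

\subsection{Outline of the proof and organization of the paper}

In Section~\ref{sprelim}, we fix notation and reduce Theorem~\ref{main} to a statement about irreducible modules, Theorem~\ref{irr}.

In Section~\ref{skernel}, we construct kernel elements. We place two elements of a Burau kernel on disks that share a single puncture. They lie in different free factors of the group that pushes this puncture, so they do not commute. Nevertheless, their images commute in suitable modules. Iterating this observation proves Theorem~\ref{hecke}. We then let the point at infinity play the role of the shared puncture, which handles the representation of dimension $\binom n2-1$. These two constructions rule out the large proper composition factors of $L_n(q,t)$.

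In Section~\ref{sproof}, we prove Theorem~\ref{irr}. A count shows that a small module cannot detect three disjoint groups of strands simultaneously. We deduce that a small faithful irreducible module contains a vector that behaves like a root vector of the Burau representation at both ends of the disk. An argument with arcs shows that such a vector determines the module, which is therefore a composition factor of some $L_n(q,t)$. In Section~\ref{sstronger}, we extend the result to dimensions up to $(1-\varepsilon)n^2$.

Several ingredients have earlier sources. The reduction to irreducible modules is an idea of Long~\cite{long}. Bounding dimensions with commuting subgroups is a standard device, used for instance in~\cite{lr}. The study of the images of the operators $\sigma_i-1$ goes back to~\cite{formanek,sysoeva2}. The vectors indexed by pairs of arcs are modeled on the homology classes in~\cite{lawrence,biglinear,bigLK}. Reducible specializations of $L_n(q,t)$ were studied by Bigelow~\cite{bigLK} and by Levaillant and Wales~\cite{lw}, although we will not need their results.

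\subsection{Further work}

The bound $n\geq 70$ comes from two crude counts and can surely be lowered. Some bound is necessary, because $B_3$ has a faithful representation of dimension $2$. Theorem~\ref{hecke} does not decide whether the full Jones representation is faithful, since it says nothing about diagrams with a shorter first row. We also do not decide whether the bound of Theorem~\ref{main} is attained over $\mathbb Q$ or in positive characteristic.

\section{Braid modules and their kernels}\label{sprelim}

Subsections~\ref{ssnot} and~\ref{ssess} collect the facts about braids and the Burau representation that we use. Subsection~\ref{ssred} reduces the main result to the irreducible case. Modules are left modules, and they are finite-dimensional whenever composition factors are mentioned.

\subsection{Notation and standard facts}\label{ssnot}

We view $B_n$ as the mapping class group of a disk with punctures $1,\dots,n$ on a horizontal line. An \textit{arc} is an embedded arc joining two distinct punctures. Disjoint arcs have no common endpoint. The generator $\sigma_i$ is the half twist about the segment $e_i$ from $i$ to $i+1$. We put
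\[d_i=\sigma_i-1.\]
For an interval $J\subseteq[1,n]$, let $B_J$ be the subgroup generated by the $\sigma_i$ with $i,i+1\in J$. The Garside element $\Delta$ conjugates $\sigma_i$ to $\sigma_{n-i}$, and $\Delta^2$ generates the center. The following facts are standard for $n\geq 4$; see~\cite{fm}.

\begin{description}
\item[(F1)] The group $B_n$ acts transitively on ordered $k$-tuples of pairwise disjoint arcs. Two ordered families of pairwise disjoint intervals with matching sizes give simultaneously conjugate families of subgroups $B_J$.

\item[(F2)] The pure braid group $P_n$ is generated by the elements
\[A_{ij}=(\sigma_{j-1}\cdots\sigma_{i+1})\sigma_i^2(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}
=(\sigma_{j-2}\cdots\sigma_i)^{-1}\sigma_{j-1}^2(\sigma_{j-2}\cdots\sigma_i),\]
and $\Delta^2$ is a product in which each of them occurs once. Hence $P_n$ is contained in both $\langle\sigma_1,\dots,\sigma_{n-2},\sigma_{n-1}^2\rangle$ and $\langle\sigma_1^2,\sigma_2,\dots,\sigma_{n-2},\sigma_{n-1}^2,\Delta^2\rangle$.

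\item[(F3)] The elements $A_{1n},\dots,A_{n-1,n}$ freely generate a normal subgroup $F_n$ of $P_n$. Its centralizer in $B_n$ is the center. Indeed, a braid centralizing $F_n$ fixes a star of $n-1$ arcs whose complement is an annulus.

\item[(F4)] Let $D_p$ be the Dehn twist about the curve that surrounds all punctures except $p$ and avoids the downward vertical ray from $p$. The $D_p$ are conjugate, and $D_n$ is the full twist of $B_{n-1}$. The group $\Phi=\langle D_1,\dots,D_n,\Delta^2\rangle$ is normal in $B_n$. If we cap the boundary by a disk with a marked point $\infty$, the Birman exact sequence identifies $\Phi/\langle\Delta^2\rangle$ with the fundamental group of the $n$-punctured sphere based at $\infty$. Here $D_p$ corresponds to the standard loop around $p$, so any $n-1$ of the $D_p$ form a free basis. For a proper interval $J$, conjugation by $B_J$ on the free factor generated by the $D_p$ with $p\in J$ is Artin's action, which is faithful.
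\end{description}

We also use the following formula in $L_n(q,t)$, which is~\cite[Lemma 3.2]{krammer}:
\begin{equation}\label{delta}
\Delta\,x_{n+1-j,\,n+1-i}=tq^{i+j-1}x_{ij}.
\end{equation}
In particular, $\Delta^2$ acts by a scalar.

\subsection{Essentially faithful modules}\label{ssess}

\begin{definition}
A $B_n$-module is \textit{essentially faithful} if its kernel is contained in the center of $B_n$.
\end{definition}

\begin{lemma}\label{normal}
Let $n\geq 4$. If $N\leq B_n$ is normalized by $P_n$ and is not central, then $N\cap F_n\neq 1$. A finite intersection of non-trivial normal subgroups of $F_n$ is a non-abelian free group.
\end{lemma}
\begin{proof}
Choose a non-central $b\in N$. By (F3), some $b'=[b,f]$ with $f\in F_n$ is non-trivial. It lies in $N\cap P_n$, and it is non-central because its exponent sum is zero. By (F3) again, some $[b',f']\in N\cap F_n$ is non-trivial. The last assertion holds in every non-abelian free group.
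\end{proof}

\begin{lemma}\label{ess}
Let $V$ be a finite-dimensional $B_n$-module, where $n\geq 4$.
\begin{description}
\item[(i)] If $V$ is essentially faithful, then so is every twist of $V$.
\item[(ii)] If $V$ is essentially faithful, then so is one of its composition factors.
\item[(iii)] Suppose that $V$ is generated by a $P_n$-stable subspace $W$ on which some non-central pure braid acts trivially. Then $V$ is not essentially faithful.
\end{description}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{normal} in each case.

\textbf{(i)} If a twist has non-central kernel $N$, then the commutator subgroup of $N\cap F_n$ is non-central and acts trivially on $V$.

\textbf{(ii)} Otherwise, a non-abelian free subgroup of $F_n$ acts trivially on every composition factor. Its image in $\mathrm{GL}(V)$ is solvable, so a term of its derived series acts trivially on $V$.

\textbf{(iii)} The module $V$ is the sum of finitely many translates $gW$. The kernel of $P_n$ on each translate is normal in $P_n$ and non-central. These kernels have a non-central intersection.
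\end{proof}

The \textit{unreduced Burau module} of $B_m$ has basis $y_1,\dots,y_m$ and action
\begin{equation}\label{unred}
\sigma_ky_k=(1-q)y_k+qy_{k+1},\qquad \sigma_ky_{k+1}=y_k,\qquad \sigma_ky_j=y_j\quad(j\neq k,k+1).
\end{equation}
It is isomorphic to $H_m(q)/\sum_{k\leq m-2}H_m(q)d_k$, with $y_m$ corresponding to $1$. The vectors $w_k=q^k(y_k-y_{k+1})$ form a basis of the \textit{reduced Burau module} $U_m(q)$, in which
\begin{equation}\label{red}
\sigma_kw_k=-qw_k,\quad d_kw_{k-1}=w_k,\quad d_kw_{k+1}=qw_k,\quad d_kw_j=0\quad(|j-k|\geq 2).
\end{equation}
If $[m]_q=1+q+\dots+q^{m-1}$ is non-zero, then $U_m(q)$ is irreducible. Indeed, a proper submodule contains no $w_k$, so it is killed by every $d_k$. The linear system $d_1v=\dots=d_{m-1}v=0$ has determinant $\pm[m]_q$.

Let $\mathcal K\leq B_5$ be the kernel of the unreduced Burau representation over $\mathbb Z[q^{\pm1}]$. Bigelow~\cite{big5} proved that $\mathcal K\neq 1$. Its elements have exponent sum zero, as one sees from the determinant. By Lemma~\ref{normal}, \textit{the group $\mathcal K\cap F_5$ is free and non-abelian}.

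\subsection{Reduction of the main result to Theorem~\ref{irr}}\label{ssred}

\begin{theorem}\label{irr}
Let $n\geq 70$ and let $K$ be algebraically closed. Every essentially faithful irreducible $B_n$-module of dimension at most $\binom n2$ is a twist of some $L_n(q,t)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V$ be faithful of dimension at most $\binom n2$, and extend scalars to the algebraic closure. By Lemma~\ref{ess}~\textbf{(ii)}, $V$ has an essentially faithful composition factor. By Theorem~\ref{irr}, this factor is a twist of some $L_n(q,t)$. It has dimension $\binom n2$, so it is all of $V$.
\end{proof}

\section{A new construction of kernel elements}\label{skernel}

We prove Theorem~\ref{hecke} in Subsection~\ref{sshecke}. In Subsection~\ref{ssinf}, we carry out a similar construction at infinity. In Subsection~\ref{ssfactors}, we apply both to the composition factors of $L_n(q,t)$.

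\subsection{Sharing a puncture}\label{sshecke}

Let $\Pi_r$ be the $H_n(q)$-module induced from the trivial module of $H_{n-r}(q)$. It has a standard basis consisting of the words of length $n$ that contain each of the letters $1,\dots,r$ once and are otherwise filled with zeros. If $\omega'$ is obtained from $\omega$ by exchanging the letters in positions $k$ and $k+1$, then
\[
\sigma_k\omega=\begin{cases}\omega&\text{if }\omega_k=\omega_{k+1},\\ \omega'&\text{if }\omega_k<\omega_{k+1},\\ (1-q)\omega+q\omega'&\text{if }\omega_k>\omega_{k+1}.\end{cases}
\]
Suppose that $J$ is an interval of size five on which $\omega$ has at most one non-zero letter. Then $\omega$ generates a trivial or an unreduced Burau module for $B_J$. Hence the copy of $\mathcal K$ in $B_J$ fixes $\omega$.

\begin{example}
Let $r=2$ and $n=9$. Choose $g$ and $g'$ in the copies of $\mathcal K$ on $[1,5]$ and $[5,9]$, respectively. The image of $g'-1$ is spanned by words with both non-zero letters in $[5,9]$. Such a word has at most one non-zero letter in $[1,5]$, so $g$ fixes it. Thus $(g-1)(g'-1)=0$, and likewise $(g'-1)(g-1)=0$. Therefore $g$ and $g'$ commute on $\Pi_2$, although they need not commute in $B_9$.
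\end{example}

\begin{proof}[Proof of Theorem~\ref{hecke}]
Put $m=4r+1$. For $1\leq j\leq r$, put
\[Y_j=[4j-3,4j],\qquad h_j=\sigma_{m-1}\cdots\sigma_{4j+1},\qquad G_j=h_jB_{[4j-3,4j+1]}h_j^{-1},\]
where $h_r=1$. The subgroup $h_j^{-1}B_{Y_i}h_j$ is $B_{Y_i}$ for $i\leq j$, and it is the braid group of the shifted interval $Y_i+1$ for $i>j$. Hence $G_j$ contains $B_{Y_j}$ and commutes with $B_{Y_i}$ for $i\neq j$.

Fix $1\neq b\in\mathcal K\cap F_5$. Let $b_j$ be its copy on $[4j-3,4j+1]$, and put $g_j=h_jb_jh_j^{-1}$. Then $g_j$ is a non-trivial element of the free factor $\langle A_{im}:i\in Y_j\rangle$ of $F_m$. Define
\[c^{(1)}=g_1,\qquad c^{(k)}=(c^{(k-1)})^{-1}g_k^{-1}c^{(k-1)}g_k,\qquad c_r=c^{(r)}.\]
Non-trivial elements of different factors of a free product do not commute. So $c_r$ is a non-trivial element of $F_m$, and in particular it is non-central.

We now work in $H_n(q)$. Let $\fb_j$ be the span of the three elements $d_a$ with $a,a+1\in Y_j$. Let $\mathcal A_k$ be the subalgebra generated by $G_1,\dots,G_k$. It commutes with $\fb_i$ for $i>k$. Since $b$ fixes $y_5$ in~\eqref{unred}, we have $b-1\in\sum_{a\leq 3}H_5(q)d_a$, and hence
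\begin{equation}\label{gj}
g_j-1\in\mathcal A_j\fb_j.
\end{equation}
We claim that
\begin{equation}\label{ck}
c^{(k)}-1\ \in\ \sum_{j\leq k}\mathcal A_k(g_j-1)\prod_{i\leq k,\ i\neq j}\fb_i\ \subseteq\ \mathcal A_k\prod_{i\leq k}\fb_i.
\end{equation}
The inclusion follows from~\eqref{gj}. The membership is clear for $k=1$. For the inductive step, write $c=c^{(k-1)}$, so that
\[c^{(k)}-1=c^{-1}g_k^{-1}\big((c-1)(g_k-1)-(g_k-1)(c-1)\big).\]
The first product lies in $\mathcal A_{k-1}(g_k-1)\prod_{i<k}\fb_i$, because $g_k$ commutes with $\fb_i$ for $i<k$. The second lies in $\mathcal A_k\fb_k(c-1)=\mathcal A_k(c-1)\fb_k$, and the inductive hypothesis applies to it. This proves~\eqref{ck}.

Conjugation by $h_j$ carries $(g_j-1)\prod_{i\neq j}\fb_i$ to a product of $r$ commuting factors supported on disjoint intervals. One factor is $b_j-1$. Each of the other $r-1$ factors kills every word that is zero on its interval. If a word is non-zero on all of these $r-1$ intervals, then it has at most one non-zero letter on $[4j-3,4j+1]$, and it is killed by $b_j-1$. Thus $c_r$ acts trivially on $\Pi_r$, and hence on every quotient of $\Pi_r$.

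Finally, suppose that the first row of a diagram has $n-r>3n/4$ boxes, where we may assume $r\geq 1$. Then $n\geq 4r+1$. By the branching rule~\cite{jones}, the corresponding irreducible module contains a non-zero vector fixed by $B_{n-r}$.
\end{proof}

\subsection{Sharing the point at infinity}\label{ssinf}

We write $L=L_n(q,t)$ and begin with some direct consequences of Definition~\ref{defL}.

\begin{lemma}\label{Lfacts}
Assume that $q\neq 1$, and put $y_j=x_{1j}-qx_{2j}$ for $3\leq j\leq n$.
\begin{description}
\item[(i)] The $B_{[1,m]}$-module generated by $x_{12}$ is the span of the $x_{ij}$ with $j\leq m$.
\item[(ii)] We have $d_1(\sigma_1+q)L=Kx_{12}$.
\item[(iii)] The space $d_1L$ has basis $x_{12},y_3,\dots,y_n$. The group $B_{[3,n]}$ fixes $x_{12}$ and acts on the $y_j$ by~\eqref{unred}.
\end{description}
\end{lemma}
\begin{proof}
\textbf{(i)} The formula for $\sigma_kx_{1k}$ produces all the $x_{1j}$. The formula for $\sigma_kx_{kj}$ then produces the $x_{k+1,j}$, by induction on $k$.

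\textbf{(ii)--(iii)} We have $d_1x_{2j}=y_j$, $d_1x_{1j}=-y_j+tq(q-1)x_{12}$ and $d_1x_{12}\in Kx_{12}$, and $d_1$ kills the other basis vectors. Moreover, $(\sigma_1+q)y_j=tq(q-1)x_{12}\neq 0$. For $k\geq 3$, the terms of $\sigma_kx_{1j}$ and $q\sigma_kx_{2j}$ that involve $t$ are equal. The remaining terms give~\eqref{unred}.
\end{proof}

\begin{proposition}\label{infinity}
Let $n\geq 11$ and $q\neq 1$. If $L$ contains a non-zero vector fixed by $B_n$, then $L$ is not essentially faithful.
\end{proposition}
\begin{proof}
Let $v=\sum v_{ij}x_{ij}$ be fixed by $B_{[s,n]}$. For $k\geq s$, the equation $\sigma_kv=v$ gives $v_{i,k+1}=qv_{ik}$ for $i<k$, and $v_{kj}=v_{k+1,j}$ for $j>k+1$. So there are scalars $a_i$ and $a$ such that
\[v_{ij}=a_iq^j\quad(j\geq s),\qquad a_i=a\quad(i\geq s).\]
We compare the coefficients of $x_{s,s+1}$ in $\sigma_sv=v$, using the identity $q^{s+2}+(q-1)\sum_{j=s+2}^nq^j=q^{n+1}$. The result is
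\begin{equation}\label{fixed}
aq^{s+1}=tq^{n+1}\Big(aq+(q-1)\sum_{i<s}q^{s-i}a_i\Big).
\end{equation}
For $s=1$, the hypothesis shows that $z=\sum q^jx_{ij}$ is fixed by $B_n$ (and that $tq^n=1$).

Now take $s=6$. After subtracting $az$ from $v$, we may assume that $a=0$. Then~\eqref{fixed} says that $\sum_{i\leq 5}q^{-i}a_i=0$. For each $j\geq 6$, the vector $\sum_{i\leq 5}a_ix_{ij}$ is therefore a linear combination of the vectors $x_{ij}-qx_{i+1,j}=d_ix_{i+1,j}$ with $i\leq 4$. The rest of $v$ lies in the span of the $x_{ij}$ with $j\leq 5$. By Lemma~\ref{Lfacts}, this span is contained in the $B_{[1,n-5]}$-module $\sum_{k\leq n-6}d_kL$. We have proved the first of the inclusions
\begin{equation}\label{incl}
L^{B_{[6,n]}}\subseteq Kz+\sum_{k\leq n-6}d_kL,\qquad L^{B_{[1,n-5]}}\subseteq Kz+\sum_{k\geq 6}d_kL,
\end{equation}
where a superscript denotes fixed vectors. The second follows by applying $\Delta$.

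Let $b$ be a non-trivial element of the copy of $\mathcal K$ on $J=[n-4,n]$. By (F4), there is $p\in J$ such that $g=[b,D_p]$ is, modulo the center, a non-trivial element of the free factor associated with $J$. By Lemma~\ref{Lfacts}~\textbf{(iii)}, $b$ acts trivially on $d_1L$. Both $b$ and $D_p$ commute with $B_{[1,n-5]}$. Hence $g$ acts trivially on $d_1L$, and conjugation inside $B_{[1,n-5]}$ gives
\[(g-1)d_k=d_k(g-1)=0\qquad(k\leq n-6).\]
Applying $\Delta$ to Lemma~\ref{Lfacts}~\textbf{(iii)} shows that the copy of $\mathcal K$ on $[1,5]$ acts trivially on $d_{n-1}L$. The same construction therefore gives $g'\in\Phi$, non-trivial in the free factor associated with $[1,5]$, such that
\[(g'-1)d_k=d_k(g'-1)=0\qquad(k\geq 6).\]
The image of $g'-1$ lies in $L^{B_{[6,n]}}$, which is killed by $g-1$ according to~\eqref{incl}. Thus $(g-1)(g'-1)=0$, and similarly $(g'-1)(g-1)=0$. So $[g,g']$ acts trivially on $L$. It is non-central, because the ten elements $D_p$ involved are part of a free basis of $\Phi/\langle\Delta^2\rangle$.
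\end{proof}

\subsection{The composition factors of $L_n(q,t)$}\label{ssfactors}

\begin{proposition}\label{factors}
Let $n\geq 17$, and let $V$ be a composition factor of $L=L_n(q,t)$. Assume that $\dim V>n$ and that $V$ contains a non-zero vector fixed by $\sigma_3,\dots,\sigma_{n-3}$. If $V$ is essentially faithful, then $V=L$.
\end{proposition}
\begin{proof}
If $q=1$, then $P_n$ acts diagonally on $L$. So $q\neq 1$. Write $V=M/R$, where $R\subset M$ are submodules of $L$.

Suppose that $M\neq L$. By Lemma~\ref{Lfacts}~\textbf{(i)} and \textbf{(ii)}, $x_{12}\notin M$ and $d_1(\sigma_1+q)M=0$. So $V$ is an $H_n(q)$-module. By (F1), it is generated by a vector fixed by $B_{n-4}$. This contradicts Theorem~\ref{hecke} with $r=4$. Hence $M=L$, and it remains to show that $R=0$.

The span $L_0$ of the $x_{ij}$ with $j<n$ is the $B_{n-1}$-module $L_{n-1}(q,t)$. By~\eqref{delta}, $D_n$ acts on it by a scalar $c$. Let $\overline R$ be the image of $R$ in $L/L_0$.

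Suppose that $B_{n-1}$ acts non-trivially on $\overline R$. Then $d_k\overline R\neq 0$ for every $k\leq n-2$. The image of $d_k$ on $L/L_0$ is spanned by $x_{kn}-qx_{k+1,n}$, so $\overline R$ has codimension at most one. Hence the image of $L_0$ in $V$ has codimension at most one, and each $D_p-c$ has rank at most one on $V$. The subspace $U=\sum_p(D_p-c)V$ is $\Phi$-stable of dimension at most $n$, and $\Phi$ acts on $V/U$ by scalars. Let $\Phi'$ be the commutator subgroup of $\Phi$. The span of the vectors $gv-v$, with $g\in\Phi'$ and $v\in V$, is a $B_n$-submodule contained in $U\neq V$. It is therefore zero, so the non-central group $\Phi'$ acts trivially on $V$. This is a contradiction.

Thus $d_1R\subseteq L_0$. In the basis of Lemma~\ref{Lfacts}~\textbf{(iii)}, every vector of $d_1R$ has $y_n$-coordinate zero. The space $d_1R$ is stable under $B_{[3,n]}$. If one of its vectors had its last non-zero coordinate at $y_k$, then applying $\sigma_{n-1}\cdots\sigma_k$ would produce a non-zero $y_n$-coordinate. Hence $d_1R\subseteq Kx_{12}\cap R=0$, and $B_n$ acts trivially on $R$. Since $L$ is essentially faithful, Proposition~\ref{infinity} gives $R=0$.
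\end{proof}

\section{Proof of Theorem~\ref{irr}}\label{sproof}

Throughout this section, $K$ is algebraically closed, $n\geq 70$, and $V$ is an essentially faithful irreducible $B_n$-module of dimension at most $\binom n2$. By Schur's lemma, $\Delta^2$ acts on $V$ by a scalar. By Lemma~\ref{ess}~\textbf{(i)}, we may replace $V$ by a twist.

In Subsections~\ref{ssthree}--\ref{ssexist}, we find a vector in $V$ that satisfies a short list of relations. In Subsection~\ref{ssunique}, we show that these relations determine $V$.

\subsection{Three disjoint intervals}\label{ssthree}

For an interval $J$ of size five, let $I_J$ be the augmentation ideal of the group algebra of the commutator subgroup $B_J'$. Put $\fa_J=K[B_J]I_J=I_JK[B_J]$. This is the ideal of $K[B_J]$ generated by the differences of Artin generators. The group $B_5'$ is perfect~\cite{gorinlin}, so $I_J^2=I_J$ and $\fa_J^2=\fa_J$.

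\begin{lemma}\label{three}
If $J_1,J_2,J_3$ are pairwise disjoint intervals of size five, then $\fa_{J_1}\fa_{J_2}\fa_{J_3}V=0$.
\end{lemma}
\begin{proof}
Put $N=\lfloor n/5\rfloor\geq 14$. By (F1), we may assume that the three intervals belong to a family $J_1,\dots,J_N$ of disjoint intervals of size five. Restrict $V$ to $\prod_iB_{J_i}'$. Each composition factor is a tensor product of irreducible $B_{J_i}'$-modules. As these groups are perfect, each tensor factor is either trivial or of dimension at least two.

Suppose that some composition factor has exactly $k\geq 3$ non-trivial tensor factors. By (F1), every $k$-element subset of the intervals occurs in this way. Since $2^k\binom Nk$ is log-concave in $k$, and $N\geq 14$, we obtain
\[\dim V\geq 2^k\binom Nk\geq\min\left\{8\binom N3,\,2^N\right\}>\binom{5N+4}2\geq\binom n2,\]
a contradiction. So $I_{J_1}I_{J_2}I_{J_3}$ kills every composition factor, and a power of it kills $V$. This product equals its own square, so it kills $V$.
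\end{proof}

\subsection{Burau vectors}

The next two lemmas are general facts about braid modules. Expanding the braid relation shows that
\[\Theta:=d_1d_2d_1+d_1^2+d_1=d_2d_1d_2+d_2^2+d_2.\]

\begin{lemma}\label{dichotomy}
Let $Y$ be a $B_4$-module with $d_1d_3Y=0$, and put $P(Y)=\{u\in d_1Y:\sigma_2u=u\}$. Then $P(Y)$ contains $\sigma_1\Theta Y$ and is stable under $\sigma_1^2$.
\end{lemma}
\begin{proof}
Let $u\in\sigma_1\Theta Y$. Then $u\in d_1Y$, and also $u\in\sigma_1d_2Y=\sigma_2^{-1}d_1Y$. Hence $\sigma_3$ fixes both $u$ and $\sigma_2u$. It follows that $\sigma_2u=\sigma_3\sigma_2\sigma_3u=\sigma_2\sigma_3\sigma_2u=\sigma_2^2u$, so $u\in P(Y)$.

For the second assertion, put $g=\sigma_1^{-1}\sigma_2$ and $h=\sigma_3^{-1}\sigma_2$. The braid relations give
\[g\sigma_1g^{-1}=\sigma_1^{-2}\sigma_2\sigma_1^2,\qquad g\sigma_3g^{-1}=h\sigma_1h^{-1}.\]
If $u\in P(Y)$, then $u=hu\in hd_1Y=gd_3Y$, so $u$ is fixed by $g\sigma_1g^{-1}$. Thus $\sigma_2$ fixes $\sigma_1^2u$, which also lies in $d_1Y$.
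\end{proof}

If instead $\Theta Y=0$, then $d_1d_2w=-\sigma_1w$ for all $w\in d_1Y$. An eigenvector $w\in d_1Y$ of $\sigma_1$ then satisfies
\begin{equation}\label{root}
\sigma_1w=-qw,\qquad d_1d_2w=qw
\end{equation}
for some $q\in K^\times$. These equations imply $\sigma_1\sigma_2w=d_2w$.

\begin{lemma}\label{burauvector}
Let $4\leq m\leq n$. Suppose that $w$ satisfies~\eqref{root} and is fixed by $\sigma_3,\dots,\sigma_{m-1}$. Let $\gamma$ be a braid such that $\gamma\sigma_i\gamma^{-1}=\sigma_{i+1}$ for $1\leq i\leq m-2$, the power $\gamma^m$ commutes with $\sigma_1$, and $\gamma w=u\sigma_1\sigma_2w$ for some $u\in K^\times$. Put $w_i=(u^{-1}\gamma)^{i-1}w$ for $i\in\mathbb Z$. Then, for $1\leq j\leq m-1$,
\[
d_jw_i=\begin{cases}-(1+q)w_i& j\equiv i\pmod m,\\ w_{i+1}& j\equiv i+1\pmod m,\\ qw_{i-1}& j\equiv i-1\pmod m,\\ 0&\text{otherwise.}\end{cases}
\]
In particular, taking $\gamma=\sigma_1\cdots\sigma_{m-1}$, the $B_m$-module generated by $w$ is a quotient of $U_m(q)$.
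\end{lemma}
\begin{proof}
The braid $\tau_j=\gamma^{j-1}\sigma_1\gamma^{1-j}$ depends only on $j$ modulo $m$, and it equals $\sigma_j$ for $1\leq j\leq m-1$. We know that $\tau_1w_1=-qw_1$, $(\tau_2-1)w_1=w_2$ and $(\tau_1-1)w_2=qw_1$, and that $\tau_jw_1=w_1$ for $3\leq j\leq m-1$. Apply powers of $u^{-1}\gamma$ to these equations.
\end{proof}

\begin{lemma}\label{oneend}
There is no subspace $Y\subseteq V$, stable under $B_{[1,5]}$ and $\sigma_{n-1}^2$, such that $d_1Y$ is non-zero and is fixed pointwise by $\sigma_3,\dots,\sigma_{n-2}$.
\end{lemma}
\begin{proof}
Suppose that $Y$ exists. If $\Theta Y\neq 0$, then by Lemma~\ref{dichotomy} there is a common eigenvector of $\sigma_1^2$ and $\sigma_{n-1}^2$ in $P(Y)$. It is fixed by $\sigma_2,\dots,\sigma_{n-2}$. By (F2), it spans a $P_n$-stable line, on which the commutator subgroup of $P_n$ acts trivially. This contradicts Lemma~\ref{ess}~\textbf{(iii)}.

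If $\Theta Y=0$, choose a common eigenvector $w\in d_1Y$ of $\sigma_1$ and $\sigma_{n-1}^2$. Apply Lemma~\ref{burauvector} with $m=n-1$ and $\gamma=\sigma_1\cdots\sigma_{n-2}\sigma_{n-1}^2$, for which $\gamma^m=\Delta^2$. The span $W$ of the $w_i$ is stable under $\gamma$ and $\sigma_1,\dots,\sigma_{n-2}$, hence under $P_n$ by (F2). As $w_{i+m}$ is a non-zero multiple of $w_i$, we have $d_jW\subseteq Kw_j$ for $j\leq n-2$. So the span $W_0$ of $w_1,\dots,w_4$ is a quotient of $U_5(q)$, and $B_5$ acts trivially on $W/W_0$. Thus $\mathcal K\cap F_5$ acts on $W$ through an abelian group. Its commutator subgroup acts trivially, again contradicting Lemma~\ref{ess}~\textbf{(iii)}.
\end{proof}

\subsection{Existence of a double Burau vector}\label{ssexist}

\begin{definition}
Let $q,q'\in K^\times$. A vector $w$ in a $B_n$-module is a \textit{double Burau vector of type $(q,q')$} if it is fixed by $\sigma_3,\dots,\sigma_{n-3}$ and
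\[\sigma_1w=-qw,\quad d_1d_2w=qw,\quad \sigma_{n-1}w=-q'w,\quad d_{n-1}d_{n-2}w=q'w.\]
\end{definition}

The double Burau vectors of a given type form a subspace, and $\Delta$ interchanges the types $(q,q')$ and $(q',q)$.

\begin{proposition}\label{exist}
After a twist, $V$ contains a non-zero double Burau vector.
\end{proposition}
\begin{proof}
Put $J=[1,5]$ and $J^*=[n-4,n]$. Essential faithfulness gives $\fa_JV\neq 0$. We distinguish two cases.
\begin{description}
\item[(a)] If $\fa_J\fa_{J^*}V=0$, put $Z_0=\fa_JV$ and call $\sigma_6,\dots,\sigma_{n-1}$ the \textit{middle generators}.
\item[(b)] Otherwise, put $Z_0=\fa_J\fa_{J^*}V$ and call $\sigma_6,\dots,\sigma_{n-6}$ the middle generators.
\end{description}
The middle generators preserve $Z_0$, and they all act on it by the same operator $\Lambda$. This follows from (F1) in case \textbf{(a)} and from Lemma~\ref{three} in case \textbf{(b)}. Write the minimal polynomial of $\Lambda$ as $(X-\lambda)f(X)$, and put $Z=f(\Lambda)Z_0\neq 0$. After a twist we have $\lambda=1$, so the middle generators fix $Z$ pointwise. Moreover $Z=\fa_JZ$, and in case \textbf{(b)} also $Z=\fa_{J^*}Z$.

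For $v\in Z$ and $j\in\{3,4,5\}$, we have
\[d_1d_jv=(\sigma_1-\sigma_8)(\sigma_j-\sigma_{10})v.\]
By (F1), the operator on the right is conjugate under $B_{[1,11]}$ to $(\sigma_1-\sigma_3)(\sigma_6-\sigma_8)\in\fa_{[1,5]}\fa_{[6,10]}$. So it kills $V$ in case \textbf{(a)}, and it kills $\fa_{J^*}V$ in case \textbf{(b)}. In both cases, $d_1Z$ is fixed pointwise by $\sigma_3,\sigma_4,\sigma_5$. Also $d_1Z\neq 0$, since $\fa_JZ\neq 0$. Thus Lemma~\ref{oneend}, with $Y=Z$, excludes case \textbf{(a)}.

In case \textbf{(b)}, the symmetric argument shows that $d_{n-1}Z$ is fixed pointwise by $\sigma_{n-5},\sigma_{n-4},\sigma_{n-3}$. Put $\Theta^*=\Delta\Theta\Delta^{-1}$ and
\[Y=\{u\in d_{n-1}Z:\sigma_{n-2}u=u\}.\]
This space is stable under $B_J$, and $d_1Y$ is fixed pointwise by $\sigma_3,\dots,\sigma_{n-2}$. By Lemma~\ref{dichotomy}, applied to $\sigma_{n-1},\sigma_{n-2},\sigma_{n-3}$, the space $Y$ is stable under $\sigma_{n-1}^2$ and contains $\sigma_{n-1}\Theta^*Z$. Lemma~\ref{oneend} gives $d_1Y=0$, so $B_J$ acts trivially on $Y$. Hence
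\[\sigma_{n-1}\Theta^*Z=\fa_J\sigma_{n-1}\Theta^*Z\subseteq\fa_JY=0.\]
Thus $\Theta^*Z=0$, and by symmetry $\Theta Z=0$.

Finally, $d_1d_{n-1}Z\neq 0$, since $\fa_J\fa_{J^*}Z\neq 0$. Any common eigenvector of $\sigma_1$ and $\sigma_{n-1}$ in $d_1d_{n-1}Z$ is a double Burau vector, by~\eqref{root} and its counterpart at the other end.
\end{proof}

\begin{lemma}\label{equal}
If $V$ contains a non-zero double Burau vector $w$ of type $(q,q')$, then $q=q'$ and $\dim V>n$.
\end{lemma}
\begin{proof}
The integers $5,6,7$ are pairwise coprime, so at most one of $[5]_q,[6]_q,[7]_q$ vanishes, and likewise for $q'$. Choose $m\in\{5,6,7\}$ with $[m]_q[m]_{q'}\neq 0$. Put $N=\lfloor n/m\rfloor$, and choose disjoint intervals $J_1,\dots,J_N$ of size $m$ with $1\in J_1$ and $n\in J_N$.

By Lemma~\ref{burauvector}, the module that $w$ generates under $\prod_iB_{J_i}$ is the irreducible module $U_m(q)\otimes 1\otimes\dots\otimes 1\otimes U_m(q')$, where the generators of the last factor are numbered from the right. By (F1), $V$ contains such a submodule for every ordered pair of distinct intervals.

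If $q\neq q'$, these $N(N-1)$ submodules are pairwise non-isomorphic, because a generator has determinant $-q$ on $U_m(q)$. Then
\[\dim V\geq N(N-1)(m-1)^2\geq\Big(\frac{m-1}m\Big)^2(n-m+1)(n-2m+1)>\binom n2\]
for $n\geq 70$, a contradiction. So $q=q'$. Counting unordered pairs instead gives $\dim V>\frac12\binom n2>n$.
\end{proof}

\subsection{A double Burau vector determines the module}\label{ssunique}

\begin{proposition}\label{rankone}
Let $M$ be a $B_n$-module generated by a double Burau vector $w$ of type $(q,q)$ that is an eigenvector of $\Delta$. Then $d_1d_{n-1}M=Kw$.
\end{proposition}
\begin{proof}
We have $q^2w=d_1d_{n-1}d_2d_{n-2}w$, which gives one inclusion. We prove the other in four steps.

\textit{Step 1: lines indexed by pairs of arcs.} The stabilizer of the ordered pair $(e_1,e_{n-1})$ is generated by $\sigma_1$, $\sigma_{n-1}$, and the braids obtained by doubling the first and last strands of an $(n-2)$-braid in which those two strands return to their own positions. By (F2), applied to $B_{n-2}$, it is generated by
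\[\sigma_1,\quad\sigma_{n-1},\quad\sigma_3,\dots,\sigma_{n-3},\quad\sigma_2\sigma_1^2\sigma_2,\quad\sigma_{n-2}\sigma_{n-1}^2\sigma_{n-2},\quad\Delta^2.\]
Lemma~\ref{burauvector} and~\eqref{red} give $\sigma_2\sigma_1^2\sigma_2w=qw$, and similarly at the other end. So all these generators preserve $Kw$. So does $\Delta$, which exchanges the two arcs. By (F1), the rule
\[\ell(ge_1,ge_{n-1})=Kgw\qquad(g\in B_n)\]
defines a line $\ell(a,b)$ for each unordered pair of disjoint arcs $a,b$. These lines span $M$. Since $\sigma_3w=w$, the half twist about any arc disjoint from $a\cup b$ fixes $\ell(a,b)$ pointwise.

\textit{Step 2: a relation for triangles.} The arcs $e_1$, $e_2=\sigma_1\sigma_2e_1$ and $\sigma_2e_1$ bound a triangle. Paired with $e_{n-1}$, they give the vectors $w$, $d_2w$ and $w+d_2w$, each of which lies in the span of the other two. By a change of coordinates,
\begin{equation}\label{triangle}
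\ell(a,b)\subseteq\ell(a',b)+\ell(a'',b)
\end{equation}
whenever $a,a',a''$ bound an embedded triangle that is disjoint from $b$ and has no puncture in its interior.

\textit{Step 3: cutting arcs.} Divide the disk by vertical lines into $n$ strips, each containing one puncture, and make $a$ and $b$ transverse to these lines. Suppose that $a\cup b$ enters the strip of a puncture $p$ that is not an endpoint of $a$ or $b$. Join $p$ to $a\cup b$ by a path inside this strip, stopping when it first meets, say, $a$. Cut $a$ at that point and extend both halves along the path to $p$. This gives arcs $a'$ and $a''$ that bound a thin triangle with $a$, disjoint from $b$.

The crossings of $a$ with the vertical lines are divided between $a'$ and $a''$. Each receives at least one, since the endpoints of $a$ lie outside the strip. By~\eqref{triangle} and induction on the number of crossings, $M$ is spanned by the lines $\ell(a,b)$ for which $a\cup b$ enters only the strips of its four endpoints.

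\textit{Step 4: the remaining pairs.} For such a pair, the strips entered by $a$ form an interval, and so do those entered by $b$. If the two intervals meet, then $a\cup b$ lies in four consecutive strips. It is then disjoint from $e_1$ or from $e_{n-1}$, so $d_1d_{n-1}$ kills $\ell(a,b)$.

If the intervals are disjoint, then each has size two, and $\{a,b\}=\{e_i,e_j\}$ with $i<j$. Again $d_1d_{n-1}$ kills the line, unless $i\leq 2$ and $j\geq n-2$. In that case the line is spanned by $gg^*w$ for some $g\in B_{[1,3]}$ and $g^*\in B_{[n-2,n]}$. By Lemma~\ref{burauvector}, $d_1gw\in Kw$ and $d_{n-1}g^*w\in Kw$. Therefore $d_1d_{n-1}gg^*w\in Kw$.
\end{proof}

\begin{corollary}\label{unique}
Let $V_1,V_2$ be irreducible $B_n$-modules containing non-zero double Burau vectors $v_1,v_2$ of the same type $(q,q)$. If $v_1$ and $v_2$ are eigenvectors of $\Delta$ with the same eigenvalue, then $V_1\cong V_2$.
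\end{corollary}
\begin{proof}
Let $M\subseteq V_1\oplus V_2$ be generated by $(v_1,v_2)$. By Proposition~\ref{rankone}, $d_1d_{n-1}$ has rank one on each of $M$, $V_1$ and $V_2$. So $M\neq V_1\oplus V_2$. As $M$ maps onto both irreducible summands, it is the graph of an isomorphism.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{irr}]
By Proposition~\ref{exist} and Lemma~\ref{equal}, after a twist the space of double Burau vectors of some type $(q,q)$ in $V$ is non-zero, and $\dim V>n$. This space is stable under $\Delta$. Choose an eigenvector of $\Delta$ in it, and write the eigenvalue as $tq^n$ with $t\in K^\times$.

In $L_n(q,t)$, put $r_i=x_{in}-x_{i,n-1}$ for $i\leq n-2$. For $k\leq n-3$, the terms involving $t$ in Definition~\ref{defL} cancel, leaving
\[\sigma_kr_k=qr_{k+1},\qquad\sigma_kr_{k+1}=r_k+(1-q)r_{k+1},\qquad\sigma_kr_i=r_i\quad(i\neq k,k+1).\]
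Consider the vector
\[w=r_1-qr_2=x_{1n}-x_{1,n-1}-qx_{2n}+qx_{2,n-1}.\]
It satisfies~\eqref{root} and is fixed by $\sigma_3,\dots,\sigma_{n-3}$. Formula~\eqref{delta} gives $\Delta w=tq^nw$. Applying $\Delta$ to~\eqref{root}, we see that $w$ is a double Burau vector of type $(q,q)$.

Let $V'$ be an irreducible quotient of the submodule generated by $w$. The image of $w$ in $V'$ is non-zero, so $V\cong V'$ by Corollary~\ref{unique}. Thus $V$ is a composition factor of $L_n(q,t)$, and it satisfies the hypotheses of Proposition~\ref{factors}. We conclude that $V\cong L_n(q,t)$.
\end{proof}

\section{A stronger version of the main result}\label{sstronger}

For large $n$, the Lawrence--Krammer--Bigelow representation remains the only source of faithfulness up to almost twice its own dimension.

\begin{theorem}
For every $\varepsilon>0$ there is $n_0$ with the following property. Let $n\geq n_0$ and let $K$ be algebraically closed. Every faithful representation of $B_n$ over $K$ of dimension at most $(1-\varepsilon)n^2$ has a composition factor that is a twist of an irreducible $L_n(q,t)$.
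\end{theorem}
\begin{proof}
By Lemma~\ref{ess}~\textbf{(ii)}, it suffices to prove Theorem~\ref{irr} with $(1-\varepsilon)n^2$ in place of $\binom n2$. The bound on the dimension was used only in Lemmas~\ref{three} and~\ref{equal}.

In Lemma~\ref{three}, the quantity $\min\{8\binom N3,2^N\}$ exceeds $n^2$ for large $n$. In Lemma~\ref{equal}, replace $5,6,7$ by the pairwise coprime integers $m_0,m_0+1,m_0+2$, where $m_0\geq 5$ is odd and $(1-1/m_0)^2>1-\varepsilon$. For each of these three values of $m$, we have
\[\Big(\frac{m-1}m\Big)^2(n-m+1)(n-2m+1)>(1-\varepsilon)n^2\]
once $n$ is large. Both lemmas therefore hold, and the rest of the proof is unchanged.
\end{proof}

\end{document}
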